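\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}
\setenumerate[1]{label=(\roman*)}

\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\Homeo}{\mathrm{Homeo}}
\newcommand{\Isom}{\mathrm{Isom}}
\newcommand{\Symp}{\mathrm{Symp}}
\newcommand{\Emb}{\mathrm{Emb}}
\newcommand{\Map}{\mathrm{Map}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\PU}{\mathrm{PU}}
\newcommand{\str}{\mathrm{str}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\free}{\mathrm{free}}
\newcommand{\interior}{\mathrm{int}}
\newcommand{\oH}{\mathrm{H}}
\newcommand{\bfZ}{\mathbf{Z}}
\newcommand{\bfR}{\mathbf{R}}
\newcommand{\bfC}{\mathbf{C}}
\newcommand{\bfF}{\mathbf{F}}
\newcommand{\CP}{\mathbf{CP}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\lra}{\longrightarrow}
\newcommand{\circled}[1]{\textcircled{\scriptsize #1}}

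\newtheorem{bigthm}{Theorem}
\renewcommand{\thebigthm}{\Alph{bigthm}}
\newtheorem{bigcor}[bigthm]{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{conv}[thm]{Convention}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\begin{document}

\title[Diffeomorphisms of the complex projective plane]{Diffeomorphisms of the complex projective plane\\ and the generalised Smale conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the diffeomorphism group of $\CP^2$ is not homotopy equivalent to its isometry group: for every prime $p$, its identity component has nontrivial mod $p$ homology in infinitely many degrees. The same holds for every connected sum of copies of $\CP^2$, $\overline{\CP}{}^2$, and $S^2\times S^2$. As a consequence, the space of symplectic forms on $\CP^2$ isotopic to the Fubini--Study form is not contractible.
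\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Diffeomorphisms and isometries}
For a closed manifold $M$ with a preferred Riemannian metric, the \emph{generalised Smale conjecture} predicts that the inclusion
\begin{equation}\label{equ:smale}
\Isom(M)\lra\Diff(M)
\end{equation}
is a homotopy equivalence. In terms of bundles, it says that each smooth $M$-bundle carries an essentially unique fibrewise metric of the preferred kind. This is true for $S^2$ by Smale \cite{Smale}, for $S^3$ by Hatcher \cite{Hatcher}, and for all spherical space forms of dimension three by work culminating in that of Bamler--Kleiner \cite{BamlerKleiner}. In dimension four there are three closed simply connected homogeneous spaces, and the situation is as follows.

\subsubsection*{\circled{1} The sphere}
Watanabe \cite{Watanabe} disproved the conjecture for $S^4$ by evaluating Kontsevich's configuration space integrals on families built from trivalent graphs. More recently, exotic mapping classes of $S^4$ have been the subject of work by Gabai--Gay--Hartman \cite{GGH} and Kang--Park--Taniguchi \cite{KPT}.

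\subsubsection*{\circled{2} The product of two spheres}
For $S^2\times S^2$ the conjecture fails on fundamental groups, since a circle action on the second Hirzebruch surface gives a loop of infinite order (see \cite{Gromov,AbreuMcDuff}).

\subsubsection*{\circled{3} The complex projective plane}
Here the isometry group is $\PU(3)\rtimes\bfZ/2$, and the available evidence has been in favour of the conjecture. The group $\PU(3)$ is homotopy equivalent to the symplectomorphism group by a theorem of Gromov \cite{Gromov}, it is rationally equivalent to the identity component of the space of homotopy automorphisms (see \cite{Sasao}), and it detects the rational tautological ring by work of Baraglia \cite{Baraglia}. Lin--Xie \cite{LinXie} showed that $\Diff(M)\to\Homeo(M)$ is not a weak equivalence for any compact orientable $4$-manifold, but this leaves open which of the two groups is the complicated one. To our knowledge, neither configuration space integrals nor gauge theory for families (surveyed in \cite{Konno}) has produced a homotopy class of diffeomorphisms of $\CP^2$ that does not come from isometries.

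\subsubsection{Main result}
We settle this remaining case. Write $\Diff_0(M)\subset\Diff(M)$ for the identity component.

\begin{bigthm}\label{bigthm:cp2}
The inclusion $\PU(3)\subset\Diff_0(\CP^2)$ is not a homotopy equivalence. More precisely, the map
\[\pi_k(\PU(3))\lra\pi_k(\Diff(\CP^2))\]
is split injective for $k\ge3$, and for each prime $p$ there are infinitely many $k$ for which multiplication by $p$ is not bijective on its cokernel.
\end{bigthm}

\subsection{Symplectic forms}
Let $\cS(\CP^2)$ be the path component of the Fubini--Study form in the space of symplectic forms in its cohomology class. Together with Gromov's theorem, Theorem~\ref{bigthm:cp2} has the following consequence. It shows that no flow on this space, such as the one proposed by Donaldson \cite{Donaldson}, can contract it to a point.

\begin{bigcor}\label{bigcor:symplectic}
The group $\pi_k(\cS(\CP^2))$ is nontrivial for infinitely many $k$. For infinitely many $k$ there is a smooth $\CP^2$-bundle over $S^{k+1}$ that admits no fibrewise symplectic form.
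\end{bigcor}

\subsection{Other $4$-manifolds}
One cannot rescue \eqref{equ:smale} by replacing $\PU(3)$ with another Lie group, and this is not particular to $\CP^2$. We call a $4$-manifold \emph{standard} if it is diffeomorphic to $S^4$ or to a connected sum of copies of $\CP^2$, $\overline{\CP}{}^2$, and $S^2\times S^2$.

\begin{bigthm}\label{bigthm:infinite}
Let $M$ be a standard $4$-manifold and $p$ a prime.
\begin{enumerate}
\item The algebra $\oH^*(B\Diff_0(M);\bfF_p)$ is not finitely generated.
\item The group $\oH_k(\Diff_0(M);\bfF_p)$ is nontrivial for infinitely many $k$.
\end{enumerate}
In particular, $\Diff_0(M)$ is not homotopy equivalent to a finite-dimensional CW complex.
\end{bigthm}

\begin{rem}
By Fintushel's classification of circle actions \cite{Fintushel} and the three-dimensional Poincar\'e conjecture, a closed simply connected Riemannian $4$-manifold with infinite isometry group is standard. So \eqref{equ:smale} is not an equivalence for any such manifold. For $M=S^4$ we obtain a disproof of the Smale conjecture that is independent of \cite{Watanabe}.
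\end{rem}

\begin{rem}
Our argument does not name the degrees in which the new classes lie, nor does it decide whether they are rationally nontrivial. It says nothing about $\pi_0(\Diff(\CP^2))$.
\end{rem}

\subsection{Exotic bundles}
These results are deduced from the existence of many bundles over one particular base. A standard $4$-manifold has an effective action of the torus $T=S^1\times S^1$. Restricting it to the subgroup $G\cong(\bfZ/p)^2$ of elements of order dividing $p$ and taking homotopy orbits gives a smooth $M$-bundle $E_\infty\to BG$. For $M=\CP^2$ this is the projectivisation of a sum of three line bundles.

\begin{bigthm}\label{bigthm:bundles}
Let $M$ be a standard $4$-manifold and $p$ a prime. There are smooth $M$-bundles $E_1,E_2,\ldots$ over $BG$ with structure group $\Diff_0(M)$ such that
\begin{enumerate}
\item no two of $E_1,E_2,\ldots,E_\infty$ are isomorphic as smooth bundles,
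\item all of them are isomorphic as topological bundles, and
\item $E_j$ and $E_\infty$ are isomorphic as smooth bundles over the $j$-skeleton of $BG$.
\end{enumerate}
\end{bigthm}

\subsection{Structure of the proof of Theorem~\ref{bigthm:bundles}}
Our invariant is related to the work of Krannich and Randal-Williams \cite{KRW}, who study diffeomorphisms of discs through the homotopy theory of spaces of embeddings. In their Appendix B they apply this point of view to embeddings of two points. They show that Kontsevich's first class can be read off, without integration, from the fibre homotopy type of the compactified two-point configuration bundle together with a map on its boundary. The interior of that bundle is trivialised by the Alexander trick, so all the information lies in the boundary. We use an invariant of this kind, with $G$ as the set of points. There are three steps.

\begin{enumerate}[label=(\Roman*),leftmargin=0.9cm]
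\item In Section~\ref{sec:linking} we consider a free $G$-action on a compact $4$-manifold $X$ with the homology of $T$. The graphs of the elements of $G$ are disjoint in $X\times X$, and we measure how they link. The answer is a logarithmic derivative of the Reidemeister torsion of $X/G$.
\item In Section~\ref{sec:invariance} we take $X$ to be the compactified free part of a $G$-action on $M$. It is a fixed set in the compactified configuration space of $M$. Using the generalised Sullivan conjecture, we show that the $p$-divisibility of the linking class depends only on the associated smooth bundle over $BG$.
\item In Section~\ref{sec:actions} we alter the torsion by equivariant surgeries in the free part. These surgeries become trivial once the non-free orbits are filled back in, much as the claspers in \cite[Section 6]{KRW} do when a handle is filled. They therefore give new actions on the same manifold.
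\end{enumerate}
Section~\ref{sec:proofs} assembles the proofs of the results stated above.

Several ideas are borrowed. Exotic actions of finite $p$-groups were used to produce exotic Euclidean bundles by Galatius--Randal-Williams \cite{GRW}. The actions in (III) are modelled on the counterexamples to the higher-dimensional Smith conjecture \cite{Giffen}, in particular on the handle construction of Sumners \cite{Sumners}. That two-point configuration spaces see more than homotopy type is due to Longoni--Salvatore \cite{LongoniSalvatore}. The formula in (I) is a relative of the formula of Geoghegan--Nicas \cite{GeogheganNicas} relating one-parameter traces to torsion, and of Lescop's formula \cite{Lescop} relating equivariant propagators of $3$-manifolds to the logarithmic derivative of the Alexander polynomial. We prove the version that we need.

\begin{conv}
We fix a prime $p$ and generators $g,h$ of $G=\{z\in T\mid z^p=1\}$, which we write multiplicatively. Homology has integer coefficients unless others are displayed. Diffeomorphism groups carry the $C^\infty$-topology, and $\Diff_\partial(-)$ denotes the diffeomorphisms that are the identity near the boundary.
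\end{conv}

\section{Linking of graphs and Reidemeister torsion}\label{sec:linking}
In this section we attach a number $\nu(X)$ to certain $4$-manifolds with a free $G$-action. The main result is Theorem~\ref{thm:formula}, which allows one to compute it from Reidemeister torsion.

\subsection{The linking class}\label{sec:definition}
For a space $K$ with a free $G$-action and an invariant subspace $\partial K$, we set
\[F(K)=\{(x,y)\in K\times K\mid x\neq y\text{ and }hx\neq y\},\qquad F_\partial(K)=F(K)\cap(K\times\partial K).\]
As the action is free, each $a\in G\setminus\{1,h^{-1}\}$ defines a map of pairs
\[\gamma_a\colon(K,\partial K)\lra(F(K),F_\partial(K)),\qquad y\longmapsto(ay,y).\]
We will use it for $a=g$ and $a=gh^{-1}$.

\begin{dfn}\label{dfn:admissible}
A compact oriented smooth $4$-manifold $X$ with a free orientation-preserving smooth $G$-action is \emph{admissible} if
\begin{enumerate}
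\item there is a map $X\to T$ that induces an isomorphism on homology,
\item $G$ acts trivially on $\oH_*(X)$, and
\item $\partial X$ is a $3$-torus.
\end{enumerate}
\end{dfn}

By Lefschetz duality, $\oH_*(X,\partial X)$ is then also free abelian with trivial $G$-action.

\begin{dfn}
The \emph{linking class} of an admissible $X$ is
\[\lambda(X)=(\gamma_g)_*[X]-(\gamma_{gh^{-1}})_*[X]\in\oH_4(F(X),F_\partial(X)).\]
We write $\nu(X)\in\{0,1,\ldots,\infty\}$ for the supremum of those $r$ for which $\lambda(X)$ is divisible by $p^r$, or equivalently maps to zero in $\oH_4(F(X),F_\partial(X);\bfZ/p^r)$.
\end{dfn}

\subsection{The torsion formula}
Let $X$ be admissible and $\xi\in\oH^1(X/G;\bfC)=\oH^1(X;\bfC)$. Let $R=\prod_{\chi\neq1}\bfC[[s]]$, where $\chi$ runs through the nontrivial characters of $G$. Using the homomorphism $\oH_1(X/G)\to G$ that classifies the covering, we define
\[\phi_\xi\colon\oH_1(X/G)\lra R^\times,\qquad z\longmapsto\big(\chi(z)\,e^{s\xi(z)}\big)_{\chi\neq1}.\]
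Modulo $s$, the chain complex of $X/G$ with these local coefficients computes the nontrivial eigenspaces of $G$ on $\oH_*(X;\bfC)$, which vanish. The complex is therefore acyclic, and it has a Reidemeister torsion (see \cite{Milnor})
\[\tau(X/G)=(\tau_\chi(s))_{\chi\neq1}\in R^\times/\pm\mathrm{im}(\phi_\xi).\]

\begin{thm}\label{thm:formula}
For an admissible $X$, the class $\lambda(X)$ lies in a direct summand of $\oH_4(F(X),F_\partial(X))$ that can be identified with $\oH_1(X)$ in such a way that
\begin{equation}\label{equ:formula}
\xi(\lambda(X))=\pm\sum_{\chi\neq1}\chi(g)\,|1-\chi(h)|^2\,\frac{\tau_\chi'(0)}{\tau_\chi(0)}\qquad\text{for all }\xi\in\oH^1(X;\bfC).
\end{equation}
\end{thm}

The right-hand side is well defined. Multiplying the torsion by $\pm\phi_\xi(z)$ adds the same number $\xi(z)$ to all logarithmic derivatives, and $\sum_{\chi\neq1}\chi(g)|1-\chi(h)|^2=0$.

We prove the theorem after three lemmas.

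\subsection{A smaller model}
Let $X^+=X\cup(\partial X\times[0,1])$ be the result of attaching an external collar. Let $r_t\colon X^+\to X^+$ be the deformation that scales the collar coordinate by $1-t$, so that $r=r_1$ is a retraction onto $X$. As $X^+$ is equivariantly diffeomorphic to $X$, we may use it to compute the linking class. Put
\[P=X\times X^+,\qquad P_\partial=X\times\partial X^+,\qquad F=P\setminus(\Gamma_1\cup\Gamma_h),\]
where $\Gamma_a=\{(x,ax)\mid x\in X\}$. Note that $P_\partial\subset F$.

\begin{lem}\label{lem:model}
The inclusion $(F,P_\partial)\subset(F(X^+),F_\partial(X^+))$ is an equivalence of pairs, and $\gamma_a$ is homotopic as a map of pairs to
\[\bar\gamma_a\colon(X^+,\partial X^+)\lra(F,P_\partial),\qquad y\longmapsto(a\,r(y),y).\]
\end{lem}

\begin{proof}
The homotopy $(r_t(x),y)$ is a deformation retraction of $F_\partial(X^+)$ onto $P_\partial$. Both $F$ and $F(X^+)$ are topological manifolds with boundary, so they are equivalent to their interiors. Via the first coordinate, the interior of $F(X^+)$ is a fibre bundle over $\interior(X^+)$, and the interior of $F$ is its restriction to $\interior(X)$. This proves the first claim.

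For the second, use the homotopy $(a\,r_t(y),y)$. It stays in $F(X^+)$, because either $r_t(y)=y$, or these two points have different collar coordinates and so lie in different orbits.
\end{proof}

From now on we regard $\lambda(X)$ as an element of $\oH_4(F,P_\partial)$. Let $U_1\in\oH^4(P,F)$ be the image of the Thom class of $\Gamma_1$, and let $U_h\in\oH^4(P,F)$ be the image of its pullback along $h\times\id$, which is a Thom class of $\Gamma_h$.

\begin{lem}\label{lem:summand}
The kernel of $\oH_4(F,P_\partial)\to\oH_4(P,P_\partial)$ is a direct summand that contains $\lambda(X)$. It is isomorphic to $\oH_1(X)$ via
\[\partial Z\longmapsto(\pr_1)_*\big((U_1-U_h)\cap Z\big)\qquad\text{for }Z\in\oH_5(P,F).\]
\end{lem}

\begin{proof}
Consider the exact sequence
\[\oH_5(P,P_\partial)\lra\oH_5(P,F)\overset{\partial}{\lra}\oH_4(F,P_\partial)\lra\oH_4(P,P_\partial).\]
By the K\"unneth theorem $\oH_*(P,P_\partial)$ is free abelian, so the kernel is a summand. By the same theorem, the action of $G$ on the first factor of $P$ is trivial on the homology and cohomology of $(P,P_\partial)$. As maps to $(P,P_\partial)$, the two maps $\bar\gamma_g$ and $\bar\gamma_{gh^{-1}}$ differ by this action, so $\lambda(X)$ lies in the kernel.

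Capping with $U_1$ and $U_h$ and projecting to $X$ gives the Thom isomorphism $\oH_5(P,F)\cong\oH_1(X)\oplus\oH_1(X)$. The classes $U_1$ and $U_h$ have the same image in $\oH^4(P,P_\partial)$, so the image of $\oH_5(P,P_\partial)$ is contained in the diagonal. It is the whole diagonal, since $z\times[X^+]$ maps to $\pm(z,z)$. Taking the difference of the two coordinates thus identifies the cokernel with $\oH_1(X)$.
\end{proof}

\subsection{The linking class as a trace}
Choose a smooth triangulation of $X/G$ with ordered vertices and lift it to $X$. No closed simplex of $X$ then contains two distinct points of one orbit, so none meets its translate by a nontrivial element of $G$. Let $C=C_*(X;\bfC)$ be the simplicial chain complex. Represent $\xi$ by a $G$-invariant simplicial cocycle, and let
\[\Xi\colon C_k\lra C_{k-1},\qquad[v_0,\ldots,v_k]\longmapsto\xi([v_0,v_1])\,[v_1,\ldots,v_k]\]
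be the cap product with it. This operator commutes with $G$. We write $\str$ for the alternating sum of the traces of an endomorphism of $C$ of degree zero.

\begin{lem}\label{lem:trace}
If $D\colon C_*\to C_{*+1}$ satisfies $\partial D+D\partial=g-gh^{-1}$, then
\[\xi(\lambda(X))=\pm\,\str\big((1-h)\,\Xi\,D\big).\]
\end{lem}

\begin{proof}
Extend the triangulation to $X^+$ by the usual triangulation of $\partial X\times[0,1]$ without vertices in $\partial X\times(0,1)$. Then $r$ is simplicial. Let $L\subset X^+$ be the union of the closed barycentric stars of the vertices of $\partial X^+$. It is disjoint from $X$ and deformation retracts onto $\partial X^+$, so we may replace $P_\partial$ by $X\times L$.

The pair $(X^+,L)$ is a relative CW complex whose cells are the dual cells $\eta^*$ of the simplices $\eta$ of $X$. The intersection pairing identifies its cellular chain complex with the dual of $C$, shifted up by $4$. The cells $\sigma\times\eta^*$ therefore give an isomorphism of complexes
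\[C_{*+4}(P,X\times L;\bfC)\cong C\otimes C^\vee\cong\End(C).\]
Let $P'\subset F$ be the union of $X\times L$ with all closed cells $\sigma\times\eta^*$ that miss $\Gamma_1\cup\Gamma_h$. We describe the ingredients of Lemma~\ref{lem:summand} in these terms, each up to an overall sign.

\smallskip\noindent\emph{The Thom classes.} The cell $\sigma\times\eta^*$ meets $\Gamma_1$ exactly if $\eta$ is a face of $\sigma$. So no cell of dimension less than $4$ meets $\Gamma_1$, and a $4$-cell does so only if $\sigma=\eta$, in which case there is one transverse intersection point. The image of $U_1$ in $\oH^4(P,P')$ is hence represented by the intersection pairing, which on $\End(C)$ is $A\mapsto\str(A)$. It follows that $U_h$ is represented by $A\mapsto\str(hA)$.

\smallskip\noindent\emph{The graphs.} For $a\notin\{1,h^{-1}\}$, the cycle $a\in\End(C)$ is a signed sum of the cells $a\sigma\times\sigma^*$. If $x\in\sigma$ and $y\in\sigma^*$, then $x$ and $r(y)$ lie in a common simplex of $X$. Let $x_t$ be the linear path from $x$ to $r(y)$. We claim that $(ax_t,y)\in F$ for all $t$. This is clear if $y\notin X$. If $y\in X$, then $x_t$ and $y$ lie in a common simplex, so $y$ is neither $ax_t$ nor $hax_t$.

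Thus the cycle $a$ lies in $P'$, and it is homologous in $(F,X\times L)$ to the image under $\bar\gamma_a$ of its projection to $(X^+,L)$. This projection is the sum of the dual cells of all vertices of $X$, which is the fundamental class. So $a$ represents $(\bar\gamma_a)_*[X^+]$. Consequently $D$ represents a class $Z\in\oH_5(P,P';\bfC)$ whose boundary maps to $\lambda(X)$.

\smallskip\noindent\emph{The cap product.} The Alexander--Whitney diagonal on the first factor is a chain approximation to $(\pr_1,\id)\colon P\to X\times P$ that is carried by cells. So the cap product with $\pr_1^*\xi$ on $\oH_*(P,P';\bfC)$ is induced by $\Xi\otimes\id$, that is, by $A\mapsto\Xi A$.

\smallskip
Combining these descriptions with Lemma~\ref{lem:summand}, we obtain
\[\xi(\lambda(X))=\pm\langle U_1-U_h,\ \pr_1^*\xi\cap Z\rangle=\pm\,\str\big((1-h)\,\Xi\,D\big).\qedhere\]
\end{proof}

\subsection{Proof of Theorem~\ref{thm:formula}}
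In view of Lemma~\ref{lem:summand}, it remains to prove \eqref{equ:formula}. Decompose $C=\bigoplus_\chi C_\chi$ into eigenspaces for $G$. For $\chi\neq1$ the complex $C_\chi$ is acyclic, and we choose a chain contraction $\kappa_\chi$. Define $D$ to be zero on the invariants and to be $\chi(g)(1-\chi(h)^{-1})\,\kappa_\chi$ on $C_\chi$ for $\chi\neq1$. Then $\partial D+D\partial=g-gh^{-1}$, so Lemma~\ref{lem:trace} gives
\[\xi(\lambda(X))=\pm\sum_{\chi\neq1}\chi(g)\,|1-\chi(h)|^2\,\str(\Xi\kappa_\chi).\]

The chain complex of $X/G$ with coefficients in the $\chi$-component of $\phi_\xi$ is $C_\chi[[s]]$ with the differential
\[\partial_s[v_0,\ldots,v_k]=e^{s\xi([v_0,v_1])}[v_1,\ldots,v_k]+\sum_{i\ge1}(-1)^i[v_0,\ldots,\widehat{v_i},\ldots,v_k].\]
Thus $\partial_s=\partial+s\,\Xi+O(s^2)$. The map
\[u=\partial_s\kappa_\chi+\kappa_\chi\partial=\id+s\,\Xi\kappa_\chi+O(s^2)\]
is invertible and satisfies $\partial_su=\partial_s\kappa_\chi\partial=u\partial$. It is hence an isomorphism from $(C_\chi[[s]],\partial)$ to $(C_\chi[[s]],\partial_s)$. The ratio of the torsions of these two based complexes is the alternating product of the determinants of $u$, so
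\[\tau_\chi(s)/\tau_\chi(0)=1\pm s\,\str(\Xi\kappa_\chi)+O(s^2),\]
where the sign depends only on the convention for torsion. This proves \eqref{equ:formula}.\qed

\section{Configuration spaces and homotopy fixed points}\label{sec:invariance}
Let $M$ be a closed connected oriented $4$-manifold. To an effective smooth action $\rho\colon G\to\Diff(M)$ we associate the smooth $M$-bundle
\[E_\rho=EG\times_\rho M\lra BG,\]
and also a compactification $X_\rho$ of the union of the free orbits, defined in Section~\ref{sec:compactification}. The aim of this section is the following result.

\begin{thm}\label{thm:invariance}
Let $\rho$ and $\rho'$ be actions on $M$ for which $X_\rho$ and $X_{\rho'}$ are admissible. If $E_\rho$ and $E_{\rho'}$ are isomorphic as smooth bundles over $BG$, then $\nu(X_\rho)=\nu(X_{\rho'})$.
\end{thm}

\subsection{The free part as a fixed set}\label{sec:compactification}
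Let $K$ be the real Fulton--MacPherson compactification of the configuration space $\Emb(G,M)$ of $p^2$ points labelled by $G$. We use the following standard properties (see \cite{AxelrodSinger,Sinha}).
\begin{enumerate}[label=(K\arabic*)]
\item\label{K1} $K$ is a compact manifold with corners. It has a map to $\Map(G,M)$ that identifies its interior with $\Emb(G,M)$ and sends $\partial K$ to non-injective maps.
\item\label{K2} For open $U\subset M$, the part of $K$ over $\Map(G,U)$ depends only on the smooth manifold $U$.
\item\label{K3} The actions of $\Diff(M)$ and of the permutations of the labels extend to commuting actions on $K$. The first is continuous, and it is smooth on compact Lie groups that act smoothly on $M$. The second is smooth and free.
\end{enumerate}
In particular, $G$ acts freely on $K$ by the \emph{label action}, given on the interior by $(a\cdot k)(b)=k(ab)$. An action $\rho$ on $M$ gives a second $G$-action on $K$, the \emph{twisted action}
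\[a*k=\rho(a)(a^{-1}\cdot k).\]
We define $X_\rho\subset K$ to be the fixed set of the twisted action. As $G$ is abelian, the label action restricts to a free action on $X_\rho$.

\begin{lem}\label{lem:fixed}
The space $X_\rho$ has the following properties.
\begin{enumerate}
\item After smoothing corners, it is a compact smooth $G$-manifold with boundary $X_\rho\cap\partial K$. Its interior is equivariantly diffeomorphic to the free part of $\rho$.
\item If $\rho$ extends to a smooth $T$-action, then $T$ acts on $X_\rho$, and $\partial X_\rho$ has a $T$-invariant collar.
\item Performing equivariant surgeries in the free part of $M$ changes $X_\rho$ by the same surgeries in its interior.
\end{enumerate}
\end{lem}

\begin{proof}
An interior point $k$ is fixed if and only if $k(ab)=\rho(a)k(b)$ for all $a,b\in G$. So $k\mapsto k(1)$ identifies the interior fixed points with the free part of $\rho$, and the label action with $\rho$.

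Choose an inward pointing vector field on $K$ that is invariant under the label action and under $\rho(G)$, or under $T$ in case (ii). Its flow gives an invariant collar of $\partial K$. Pushing $\partial K$ along the flow to a smooth invariant transverse hypersurface identifies $K$ equivariantly with a compact smooth manifold with boundary. Passing to fixed points gives (i) and (ii).

A point of $\partial X_\rho$ lies over an equivariant map $G\to M$ that is not injective, so its image is a non-free orbit. By \ref{K2}, a neighbourhood of $\partial X_\rho$ thus depends only on an invariant neighbourhood of the non-free orbits. This implies (iii).
\end{proof}

We now apply Section~\ref{sec:definition} to $K$ with its label action. The result is a diagram
\begin{equation}\label{equ:diagram}
\gamma_g,\gamma_{gh^{-1}}\colon(K,\partial K)\lra(F(K),F_\partial(K))
\end{equation}
that does not involve $\rho$. It is a diagram of $(\Diff(M)\times G)$-spaces, where $G$ acts on labels and the actions on $K\times K$ are diagonal. So each $\rho$ gives a twisted action on the whole diagram. Its fixed points form the diagram
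\begin{equation}\label{equ:fixed-diagram}
\gamma_g,\gamma_{gh^{-1}}\colon(X_\rho,\partial X_\rho)\lra(F(X_\rho),F_\partial(X_\rho))
\end{equation}
that defines the linking class.

\begin{lem}\label{lem:finite}
With the twisted action, each of the four spaces in \eqref{equ:diagram} is $G$-homotopy equivalent to a finite $G$-CW complex.
\end{lem}

\begin{proof}
By \cite{Illman}, $K$ has a finite triangulation that is invariant under both $\rho(G)$ and the label action. After barycentric subdivision it is an ordered simplicial complex on which these groups preserve the order. In the resulting triangulation of $K\times K$, the subsets $K\times\partial K$, $\{x=y\}$, and $\{hx=y\}$ are invariant subcomplexes. Each of the four spaces is thus the complement of an invariant subcomplex, possibly empty, in a finite $G$-simplicial complex. Such a complement equivariantly deformation retracts onto a subcomplex of the barycentric subdivision.
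\end{proof}

\subsection{Completion}
We write $Y^\wedge$ for the Bousfield--Kan $\bfF_p$-completion of a space $Y$, and $Y^{hG}=\Map_G(EG,Y)$ for the homotopy fixed points of a $G$-space. Both constructions are functorial, and they send maps that are weak equivalences of underlying spaces to weak equivalences. We need the generalised Sullivan conjecture \cite{Carlsson,Lannes}, which extends Miller's theorem \cite{Miller}.

\begin{thm}[Carlsson, Lannes, Miller]\label{thm:sullivan}
For a finite $G$-CW complex $Y$, the natural map $(Y^G)^\wedge\to(Y^\wedge)^{hG}$ is a weak equivalence.
\end{thm}

Completion can change the mod $p$ homology of a non-nilpotent space such as $F(X)$. The next lemma shows that this does not affect $\nu(X)$. In it, relative homology means the reduced homology of the mapping cone.

\begin{lem}\label{lem:completion}
For an admissible $X$ and $r\ge1$, we have $\nu(X)\ge r$ if and only if $\gamma_g$ and $\gamma_{gh^{-1}}$ induce the same homomorphism
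\[\oH_4(X^\wedge,(\partial X)^\wedge;\bfZ/p^r)\lra\oH_4(F(X)^\wedge,F_\partial(X)^\wedge;\bfZ/p^r).\]
\end{lem}

\begin{proof}
The map $Y\to Y^\wedge$ is a mod $p$ homology isomorphism for nilpotent $Y$, and completion turns mod $p$ homology isomorphisms into equivalences \cite[VI.5.3, I.5.5]{BousfieldKan}. By Definition~\ref{dfn:admissible} (i) and (iii), completion therefore preserves the mod $p$ homology of $X$ and of $\partial X$. So the source is generated by the image of $[X]$.

It remains to see that $\oH_*(Y,Y';\bfZ/p^r)\to\oH_*(Y^\wedge,Y'^\wedge;\bfZ/p^r)$ is injective for any pair $(Y,Y')$. The completion is the limit of a natural tower $\{Y_n\}$ under $Y$, and $\oH_k(Y;\bfF_p)\to\{\oH_k(Y_n;\bfF_p)\}$ is an isomorphism of pro-groups \cite[III.6.5]{BousfieldKan}. By the five lemma for pro-groups, the same holds for pairs and with $\bfZ/p^r$-coefficients. In particular $\oH_k(Y,Y';\bfZ/p^r)$ injects into $\oH_k(Y_n,Y'_n;\bfZ/p^r)$ for large $n$. This map factors through the homology of the completed pair.
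\end{proof}

\subsection{Proof of Theorem~\ref{thm:invariance}}
Pulled back to $EG$, an isomorphism $E_\rho\cong E_{\rho'}$ is a continuous map $f\colon EG\to\Diff(M)$ with
\[f(ae)=\rho'(a)\,f(e)\,\rho(a)^{-1}\qquad\text{for }a\in G\text{ and }e\in EG.\]
For a $(\Diff(M)\times G)$-space $Y$, write $Y_\rho$ for $Y$ with the action twisted by $\rho$. Consider the zig-zag
\[Y_\rho\longleftarrow EG\times Y_\rho\lra Y_{\rho'},\]
in which the left map is the projection and the right map is $(e,y)\mapsto f(e)y$. Both maps are $G$-equivariant, natural in $Y$, and equivalences of underlying spaces. They thus become weak equivalences after applying $((-)^\wedge)^{hG}$.

We apply this to the spaces in \eqref{equ:diagram}. By Lemma~\ref{lem:finite} and Theorem~\ref{thm:sullivan}, we obtain a zig-zag of weak equivalences of diagrams between the completion of \eqref{equ:fixed-diagram} for $\rho$ and that for $\rho'$. By Lemma~\ref{lem:completion}, it follows that $\nu(X_\rho)=\nu(X_{\rho'})$.\qed

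\begin{rem}
Smoothness of the isomorphism is used in \ref{K3}: homeomorphisms of $M$ act on the interior of $K$, but not on $K$. Theorem~\ref{bigthm:bundles} (ii) shows that Theorem~\ref{thm:invariance} fails for topological bundles.
\end{rem}

\section{Exotic actions}\label{sec:actions}
From now on $M$ is a standard $4$-manifold. In this section we construct actions $\rho_N\colon G\to\Diff(M)$ for $N\ge0$ and compute their invariants. We write $v_p$ for the $p$-adic valuation, with $v_p(0)=\infty$, and we set $c_p=2p^2$ for odd $p$ and $c_2=16$.

\begin{thm}\label{thm:computation}
The manifold $X_N=X_{\rho_N}$ is admissible, and $\nu(X_N)=v_p(c_pN)$.
\end{thm}

\subsection{The torus action}
By Orlik--Raymond \cite{OrlikRaymond}, $M$ has a smooth $T$-action such that
\begin{enumerate}
\item the union $M^\free$ of the free orbits is equivariantly diffeomorphic to $T\times\bfR^2$,
\item all other points have a stabiliser that contains a circle, and
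\item there is an invariant disc $D^4\subset M$ on which, up to an automorphism of $T$, the action is the usual one on $D^4\subset\bfC^2$.
\end{enumerate}
For $\CP^2$ we take the maximal torus of $\PU(3)$, for which these properties are immediate. Let $\rho_0$ be the restriction of the action to $G$. Every circle in $T$ meets $G$ nontrivially, so $M^\free$ is also the free part of $\rho_0$.

By Lemma~\ref{lem:fixed} (ii), the $T$-action on $X_0$ is free on the boundary too. The quotient $X_0/T$ is a compact surface with interior $\bfR^2$, so
\[X_0\cong T\times D^2\qquad\text{and}\qquad X_0/G\cong(T/G)\times D^2.\]
We write $\pi=\pi_1(T/G)\cong\bfZ^2$ multiplicatively. It fits into an extension
\[1\lra\pi_1(T)\lra\pi\lra G\lra1.\]
Choose a primitive element $m\in\pi_1(T)$ and a lift $u\in\pi$ of $g$.

\subsection{The construction}
Let $A=S^3\times[0,1]\subset\interior(D^4)$ be a round shell about the origin. Its free part $A^\free$ deformation retracts onto a $T$-orbit, so $\pi_1(A^\free/G)=\pi$.

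We attach two $5$-dimensional handles to $(A^\free/G)\times[0,1]$, along the interior of its top. The first is an orientable $1$-handle with both feet in a small ball around the basepoint. The new top has fundamental group $\pi*\langle t\rangle$. The second is a $2$-handle, attached with any framing along an embedded circle that represents
\begin{equation}\label{equ:word}
w=t\cdot(mu)\,t\,(mu)^{-1}\cdot u\,t^{-1}u^{-1}.
\end{equation}
Sending $t$ to $1$ extends $\pi\to G$ over the fundamental group of the result. So the handles lift to the covering, and we obtain a $G$-cobordism relative to the boundary
\[W=(A\times[0,1])\cup(p^2\text{ handles of index }1)\cup(p^2\text{ handles of index }2)\]
from $A$ to a $G$-manifold $A'$.

\begin{lem}\label{lem:cancel}
Ignoring the actions, $A'$ is diffeomorphic to $A$ relative to a neighbourhood of the boundary.
\end{lem}

\begin{proof}
The level of $W$ above the $1$-handles is the connected sum of $A$ with one copy of $S^1\times S^3$ for each $a\in G$. As $A$ is simply connected, its fundamental group is free on generators $t_a$. The elements $u$ and $mu$ both map to $g\in G$, so the lift of \eqref{equ:word} that starts in the sheet $a$ represents
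\[t_a\cdot t_{ga}\cdot t_{ga}^{-1}=t_a.\]
Homotopic links of circles in a $4$-manifold are isotopic, by general position. After a non-equivariant isotopy, the attaching circle indexed by $a$ therefore meets the belt sphere of the $1$-handle indexed by $a$ in one transverse point and misses the other belt spheres. All handles cancel, whatever the framings are, so $W$ is a product.
\end{proof}

We choose such a diffeomorphism and use it to transport the action from $A'$ to $A$. The resulting action $\alpha$ agrees with $\rho_0$ near $\partial A$, so
\[\alpha(a)=\delta_a\circ\rho_0(a)\qquad\text{with}\qquad\delta_a\in\cA=\Diff_\partial(A).\]
For $N\ge1$ let $\mu_N\colon\cA\to\cA$ be the homomorphism that divides $[0,1]$ into $N$ equal intervals and applies a rescaled copy of the given diffeomorphism over each of them. It commutes with conjugation by $T$, and $\mu_N\mu_{N'}=\mu_{NN'}$. Extending diffeomorphisms of $A$ by the identity, we define
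\[\rho_N(a)=\mu_N(\delta_a)\circ\rho_0(a)\in\Diff(M).\]
As a $G$-manifold, $(M,\rho_N)$ is obtained from $(M,\rho_0)$ by replacing $N$ concentric copies of $A$ with copies of $A'$.

\subsection{Proof of Theorem~\ref{thm:computation}}
By Lemma~\ref{lem:fixed} (iii), there is a cobordism $V$ relative to the boundary from $X_0/G$ to $X_N/G$ that consists of $N$ disjoint copies of the two handles above. Sending the generators given by the $1$-handles to $1$ defines a homomorphism $\pi_1(V)\to\pi$, which we use to form chains with $\bfZ[\pi]$-coefficients. The Fox derivative of \eqref{equ:word} with respect to $t$, evaluated at $t=1$, is
\[\Delta=1+(m-1)u\in\bfZ[\pi].\]
Write $\bar\Delta=1+(m^{-1}-1)u^{-1}$. With suitable orientations and lifts of the handles, the handle decomposition and its dual give
\begin{equation}\label{equ:complexes}
\begin{aligned}
C_*(V,X_0/G)&=\big(\bfZ[\pi]^N\overset{\Delta}{\lra}\bfZ[\pi]^N\big)&&\text{in degrees $2$ and $1$},\\
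C_*(V,X_N/G)&=\big(\bfZ[\pi]^N\overset{\bar\Delta}{\lra}\bfZ[\pi]^N\big)&&\text{in degrees $4$ and $3$}.
\end{aligned}
\end{equation}

\smallskip\noindent\emph{Admissibility.} Both $\Delta$ and $\bar\Delta$ map to $1\in\bfZ[G]$. Writing $\widetilde V$ for the $G$-covering of $V$, the equivariant inclusions $X_0\subset\widetilde V\supset X_N$ are therefore homology isomorphisms. The homomorphism $\pi_1(\widetilde V)\to\pi_1(T)$ is induced by a map $\widetilde V\to T$. This map restricts to an equivalence on $X_0$, and hence to a homology isomorphism on $X_N$. The group $G$ acts trivially on $\oH_*(X_0)$, and hence on $\oH_*(X_N)$. Finally $\partial X_N=\partial X_0$ is a $3$-torus. So $X_N$ is admissible.

\smallskip\noindent\emph{The torsion.} We identify $\oH_1(X_N)$ with $\pi_1(T)$ and $\oH^1(X_N;\bfC)$ with $\Hom(\pi,\bfC)$. For $\xi$ in the latter group, the coefficient system $\phi_\xi$ is defined on all of $V$. The manifold $X_0/G$ collapses to a $2$-torus. The cellular chain complex of the torus is the Koszul complex on two elements, which has torsion $\pm1$ when it is acyclic. So $\tau(X_0/G)=1$. By multiplicativity of torsion \cite[Section 3]{Milnor}, we have
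\[\tau(X_0/G)\cdot\tau(V,X_0/G)=\tau(V)=\tau(X_N/G)\cdot\tau(V,X_N/G).\]
The two complexes in \eqref{equ:complexes} lie in degrees of the same parity, so
\[\tau(X_N/G)=\big(\phi_\xi(\Delta)/\phi_\xi(\bar\Delta)\big)^{\pm N}.\]
Since $\chi(m)=1$ and $\chi(u)=\chi(g)$, the $\chi$-components of $\phi_\xi(\Delta)$ and $\phi_\xi(\bar\Delta)$ are
\[1+s\,\xi(m)\chi(g)+O(s^2)\qquad\text{and}\qquad1-s\,\xi(m)\chi(g)^{-1}+O(s^2).\]
Thus $\tau_\chi'(0)/\tau_\chi(0)=\pm N\xi(m)(\chi(g)+\chi(g)^{-1})$, with a sign independent of $\chi$.

\smallskip\noindent\emph{The linking class.} We insert this into \eqref{equ:formula}. Including the trivial character does not change the sum, and then $x=\chi(g)$ and $y=\chi(h)$ run independently through the $p$th roots of unity. This gives
\[\xi(\lambda(X_N))=\pm N\,\xi(m)\sum_{y^p=1}|1-y|^2\sum_{x^p=1}(x^2+1)=\pm c_pN\,\xi(m),\]
because the first sum is $2p$, and the second is $p$ for odd $p$ and $4$ for $p=2$. Hence $\lambda(X_N)$ is $\pm c_pN$ times the primitive class $m\in\oH_1(X_N)$. As $\oH_1(X_N)$ is a direct summand of $\oH_4(F(X_N),F_\partial(X_N))$, we conclude that $\nu(X_N)=v_p(c_pN)$.\qed

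\section{The homotopy type of diffeomorphism groups}\label{sec:proofs}
We now prove the results stated in the introduction, beginning with Theorem~\ref{bigthm:bundles}. The bundles in question are
\[E_j=E_{\rho_N}\quad\text{for }N=p^{2j},\qquad\text{and}\qquad E_\infty=E_{\rho_0}.\]

\subsection{Restricting to skeleta}
Let $G$ act on $\cA$ by conjugation via $\rho_0$. Then $\rho_N$ factors as
\begin{equation}\label{equ:factorisation}
G\lra\cA\rtimes G\lra\Diff(M),
\end{equation}
where the first map is $a\mapsto(\mu_N(\delta_a),a)$ for $N\ge1$ and $a\mapsto(\id,a)$ for $N=0$. This first map induces a section $\sigma_N$ of the fibration $B(\cA\rtimes G)\to BG$, whose fibre is $B\cA$.

\begin{lem}\label{lem:skeleta}
For $j\ge0$ and $N=p^{2j}$, the sections $\sigma_N$ and $\sigma_0$ are homotopic over the $j$-skeleton of $BG$.
\end{lem}

\begin{proof}
The homomorphism $\mu_N$ is the product of $N$ homomorphisms $\cA\to\cA$ with commuting images, each of which is homotopic to the identity. Taking $N=2$ shows that $\pi_0(\cA)$ is abelian. In general it follows that $\mu_N$ induces multiplication by $N$ on $\pi_k(B\cA)$ for all $k\ge1$.

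Since $\mu_{p^2}$ is $G$-equivariant, it induces a self-map $\mu$ of the fibration. This map fixes $\sigma_0$ and sends $\sigma_N$ to $\sigma_{p^2N}$. We now argue by induction on $j$. The case $j=0$ holds because $B\cA$ is connected. A homotopy from $\sigma_N$ to $\sigma_0$ over the $(j-1)$-skeleton determines an obstruction class
\[o\in\oH^j(G;\pi_j(B\cA)),\]
whose vanishing implies that the two sections are homotopic over the $j$-skeleton. Applying $\mu$ gives a homotopy from $\sigma_{p^2N}$ to $\sigma_0$ over the $(j-1)$-skeleton whose obstruction class is $p^2\cdot o$. This vanishes, because $G$ has order $p^2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{bigthm:bundles}]
By Theorem~\ref{thm:computation}, the action defining $E_j$ has invariant $\nu=v_p(c_p)+2j$, and $\rho_0$ has invariant $\infty$. These values are distinct, so (i) follows from Theorem~\ref{thm:invariance}.

For (ii), note that $\cA\rtimes G\to\Homeo(M)$ factors through $\Homeo_\partial(D^4)\rtimes G$, where $\Homeo_\partial(D^4)$ is the group of homeomorphisms fixing the boundary. This group is contractible by the Alexander trick, so all the sections $\sigma_N$ become homotopic in $B(\Homeo_\partial(D^4)\rtimes G)$.

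Part (iii) follows from \eqref{equ:factorisation} and Lemma~\ref{lem:skeleta}. Since $j\ge1$, it also shows that the monodromy $G\to\pi_0(\Diff(M))$ of $E_j$ is conjugate to that of $E_\infty$. The latter is trivial because $T$ is connected. So the action defining $E_j$ takes values in $\Diff_0(M)$.
\end{proof}

\subsection{The complex projective plane}
We use the theorem of Dwyer--Zabrodsky \cite{DwyerZabrodsky}: for a compact Lie group $\Gamma$, the homotopy classes of maps $BG\to B\Gamma$ are in bijection with the conjugacy classes of homomorphisms $G\to\Gamma$. In particular, there are only finitely many.

\begin{proof}[Proof of Theorem~\ref{bigthm:cp2}]
The group $\Diff(\CP^2)$ acts on the space $S(T\CP^2)$ of tangent rays. The subgroup $\PU(3)$ acts transitively on this space, with a circle as stabiliser. The orbit map $\PU(3)\to S(T\CP^2)$ is therefore an isomorphism on $\pi_k$ for $k\ge3$. As it factors through $\Diff(\CP^2)$, this proves split injectivity.

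Let $Q$ be the homotopy fibre of $B\PU(3)\to B\Diff(\CP^2)$. Using also that $\pi_2(\PU(3))=0$, we see that $\pi_k(Q)$ is the cokernel in question for all $k\ge3$. Suppose that multiplication by $p$ is bijective on $\pi_k(Q)$ for all $k\ge n$, where $n\ge3$. Then $\oH^{k+1}(G;\pi_k(Q))=0$ for $k\ge n$, with respect to any $G$-action on the coefficients.

By Theorem~\ref{bigthm:bundles} (iii), the classifying map of $E_j$ lifts to $B\PU(3)$ over the $j$-skeleton. For $j\ge n$, obstruction theory now gives a lift over all of $BG$. By Theorem~\ref{bigthm:bundles} (i), these lifts are pairwise non-homotopic. So there are infinitely many homotopy classes of maps $BG\to B\PU(3)$, which contradicts the theorem of Dwyer--Zabrodsky.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{bigcor:symplectic}]
By Gromov's theorem \cite{Gromov}, the inclusion $\PU(3)\subset\Symp(\CP^2)$ is an equivalence. By Moser's argument, there is a fibre sequence
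\[\Symp(\CP^2)\lra\Diff_0(\CP^2)\lra\cS(\CP^2).\]
So $\pi_k(\cS(\CP^2))$ is the cokernel in Theorem~\ref{bigthm:cp2} for $k\ge3$, which proves the first claim.

For the second, take a bundle over $S^{k+1}$ whose clutching class is nonzero in this cokernel, and suppose that it has a fibrewise symplectic form. We may rescale this form to have the standard volume on each fibre. By Taubes' uniqueness theorem \cite{Taubes}, every fibre is then symplectomorphic to the standard $\CP^2$. Moser's argument reduces the structure group to $\Symp(\CP^2)\simeq\PU(3)$, so the bundle is isomorphic to one with clutching class in the image of $\pi_k(\PU(3))$. The groups $\pi_k(\PU(3))$ are finite for $k>5$, but the identification of the fibre over the basepoint may differ from the given one, so we have only shown that the clutching class lies in a translate of this image under $\pi_0(\Diff(\CP^2))$.

To finish, it suffices to show that all these translates agree. After composing with an isometry and an isotopy, a diffeomorphism $f$ of $\CP^2$ is the identity near a point. The orbit map to $S(T\CP^2)$ at a ray over this point then takes the same value on a class and on its conjugate by $f$. Hence each translate of the image of $\pi_k(\PU(3))$ meets the kernel of the orbit map trivially. This weaker statement is already enough: the kernel maps isomorphically to the cokernel in Theorem~\ref{bigthm:cp2}, so we may choose the clutching class to be a nonzero element of the kernel, and it then lies in none of the translates.
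\end{proof}

\subsection{Standard $4$-manifolds}
For Theorem~\ref{bigthm:infinite} we need two further results, from \cite{Lannes} and \cite{DwyerWilkerson}.

\begin{thm}[Lannes]\label{thm:lannes}
Let $Y$ be a simply connected space whose mod $p$ cohomology is finite-dimensional in each degree. Then two maps $BG\to Y$ are homotopic if they induce the same map on mod $p$ cohomology.
\end{thm}

\begin{thm}[Dwyer--Wilkerson]\label{thm:dw}
Let $Y$ be a simply connected $p$-complete space for which $\oH_*(\Omega Y;\bfF_p)$ is finite-dimensional. Then $\oH^*(Y;\bfF_p)$ is a finitely generated algebra.
\end{thm}

\begin{proof}[Proof of Theorem~\ref{bigthm:infinite}]
Put $Y=B\Diff_0(M)$, which is simply connected. If $\oH^*(Y;\bfF_p)$ were finitely generated, there would be only finitely many maps of graded algebras from it to $\oH^*(BG;\bfF_p)$. By Theorem~\ref{thm:lannes} there would then be only finitely many homotopy classes of maps $BG\to Y$. This contradicts Theorem~\ref{bigthm:bundles} and proves (i).

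For (ii), suppose that the connected cocommutative Hopf algebra $\oH_*(\Diff_0(M);\bfF_p)$ vanishes above degree $n$. Any finite subset of it lies in a finite-dimensional graded subcoalgebra, and this generates a finite-dimensional Hopf subalgebra. By Borel's structure theorem \cite[Theorem 7.11]{MilnorMoore}, the dual of such a subalgebra is a tensor product of algebras with one generator. A factor of dimension $e$ has top degree at least $e-1$, and $e\le2^{e-1}$. So the subalgebra has dimension at most $2^n$. This bound does not depend on the finite subset, so $\oH_*(\Diff_0(M);\bfF_p)$ is finite-dimensional.

As $Y$ is simply connected, we have $\Omega(Y^\wedge)\simeq\Diff_0(M)^\wedge$, and completion preserves the mod $p$ homology of both $Y$ and $\Diff_0(M)$ \cite[Chapter VI]{BousfieldKan}. Applying Theorem~\ref{thm:dw} to $Y^\wedge$ shows that $\oH^*(Y;\bfF_p)$ is finitely generated, which contradicts (i).
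\end{proof}

\begin{thebibliography}{KRW21}

\bibitem[AM00]{AbreuMcDuff} M.~Abreu and D.~McDuff, \emph{Topology of symplectomorphism groups of rational ruled surfaces}, J. Amer. Math. Soc. \textbf{13} (2000).

\bibitem[AS94]{AxelrodSinger} S.~Axelrod and I.~M. Singer, \emph{Chern--Simons perturbation theory. II}, J. Differential Geom. \textbf{39} (1994).

\bibitem[BK19]{BamlerKleiner} R.~Bamler and B.~Kleiner, \emph{Ricci flow and contractibility of spaces of metrics}, arXiv:1909.08710.

\bibitem[Bar23]{Baraglia} D.~Baraglia, \emph{Tautological classes of definite $4$-manifolds}, Geom. Topol. \textbf{27} (2023).

\bibitem[BK72]{BousfieldKan} A.~K. Bousfield and D.~M. Kan, \emph{Homotopy limits, completions and localizations}, Lecture Notes in Math. 304, Springer, 1972.

\bibitem[Car91]{Carlsson} G.~Carlsson, \emph{Equivariant stable homotopy and Sullivan's conjecture}, Invent. Math. \textbf{103} (1991).

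\bibitem[Don99]{Donaldson} S.~K. Donaldson, \emph{Moment maps and diffeomorphisms}, Asian J. Math. \textbf{3} (1999).

\bibitem[DW94]{DwyerWilkerson} W.~G. Dwyer and C.~W. Wilkerson, \emph{Homotopy fixed-point methods for Lie groups and finite loop spaces}, Ann. of Math. \textbf{139} (1994).

\bibitem[DZ87]{DwyerZabrodsky} W.~G. Dwyer and A.~Zabrodsky, \emph{Maps between classifying spaces}, Algebraic topology, Barcelona 1986, Lecture Notes in Math. 1298, Springer, 1987.

\bibitem[Fin78]{Fintushel} R.~Fintushel, \emph{Classification of circle actions on $4$-manifolds}, Trans. Amer. Math. Soc. \textbf{242} (1978).

\bibitem[GGH25]{GGH} D.~Gabai, D.~Gay, and D.~Hartman, \emph{Pseudo-isotopy and diffeomorphisms of the $4$-sphere I: loops of spheres}, arXiv:2505.12088.

\bibitem[GRW23]{GRW} S.~Galatius and O.~Randal-Williams, \emph{Algebraic independence of topological Pontryagin classes}, J. Reine Angew. Math. \textbf{802} (2023).

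\bibitem[GN94]{GeogheganNicas} R.~Geoghegan and A.~Nicas, \emph{Trace and torsion in the theory of flows}, Topology \textbf{33} (1994).

\bibitem[Gif66]{Giffen} C.~H. Giffen, \emph{The generalized Smith conjecture}, Amer. J. Math. \textbf{88} (1966).

\bibitem[Gro85]{Gromov} M.~Gromov, \emph{Pseudo holomorphic curves in symplectic manifolds}, Invent. Math. \textbf{82} (1985).

\bibitem[Hat83]{Hatcher} A.~E. Hatcher, \emph{A proof of the Smale conjecture, $\Diff(S^3)\simeq\mathrm{O}(4)$}, Ann. of Math. \textbf{117} (1983).

\bibitem[Ill78]{Illman} S.~Illman, \emph{Smooth equivariant triangulations of $G$-manifolds for $G$ a finite group}, Math. Ann. \textbf{233} (1978).

\bibitem[KPT26]{KPT} S.~Kang, J.~Park, and M.~Taniguchi, \emph{Exotic diffeomorphisms and psc metrics on the $4$-sphere}, arXiv:2611.37808.

\bibitem[Kon26]{Konno} H.~Konno, \emph{Diffeomorphism groups and gauge theory for families}, arXiv:2604.15087.

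\bibitem[KRW21]{KRW} M.~Krannich and O.~Randal-Williams, \emph{Diffeomorphisms of discs and the second Weiss derivative of $B\mathrm{Top}(-)$}, arXiv:2109.03500.

\bibitem[Lan92]{Lannes} J.~Lannes, \emph{Sur les espaces fonctionnels dont la source est le classifiant d'un $p$-groupe ab\'elien \'el\'ementaire}, Publ. Math. IH\'ES \textbf{75} (1992).

\bibitem[Les10]{Lescop} C.~Lescop, \emph{On the cube of the equivariant linking pairing for knots and $3$-manifolds of rank one}, arXiv:1008.5026.

\bibitem[LX23]{LinXie} J.~Lin and Y.~Xie, \emph{Configuration space integrals and formal smooth structures}, arXiv:2310.14156.

\bibitem[LS05]{LongoniSalvatore} R.~Longoni and P.~Salvatore, \emph{Configuration spaces are not homotopy invariant}, Topology \textbf{44} (2005).

\bibitem[Mil84]{Miller} H.~Miller, \emph{The Sullivan conjecture on maps from classifying spaces}, Ann. of Math. \textbf{120} (1984).

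\bibitem[Mil66]{Milnor} J.~Milnor, \emph{Whitehead torsion}, Bull. Amer. Math. Soc. \textbf{72} (1966).

\bibitem[MM65]{MilnorMoore} J.~Milnor and J.~C. Moore, \emph{On the structure of Hopf algebras}, Ann. of Math. \textbf{81} (1965).

\bibitem[OR70]{OrlikRaymond} P.~Orlik and F.~Raymond, \emph{Actions of the torus on $4$-manifolds. I}, Trans. Amer. Math. Soc. \textbf{152} (1970).

\bibitem[Sas74]{Sasao} S.~Sasao, \emph{The homotopy of $\Map(\CP^m,\CP^n)$}, J. London Math. Soc. \textbf{8} (1974).

\bibitem[Sin04]{Sinha} D.~P. Sinha, \emph{Manifold-theoretic compactifications of configuration spaces}, Selecta Math. \textbf{10} (2004).

\bibitem[Sma59]{Smale} S.~Smale, \emph{Diffeomorphisms of the $2$-sphere}, Proc. Amer. Math. Soc. \textbf{10} (1959).

\bibitem[Sum75]{Sumners} D.~W. Sumners, \emph{Smooth $\bfZ_p$-actions on spheres which leave knots pointwise fixed}, Trans. Amer. Math. Soc. \textbf{205} (1975).

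\bibitem[Tau96]{Taubes} C.~H. Taubes, \emph{$\mathrm{SW}\Rightarrow\mathrm{Gr}$: from the Seiberg--Witten equations to pseudo-holomorphic curves}, J. Amer. Math. Soc. \textbf{9} (1996).

\bibitem[Wat18]{Watanabe} T.~Watanabe, \emph{Some exotic nontrivial elements of the rational homotopy groups of $\Diff(S^4)$}, arXiv:1812.02448.

\end{thebibliography}

\end{document}
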